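\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{clly}[defi]{Corollary}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Dynamical Manin--Mumford in positive characteristic]{The dynamical Manin--Mumford and Bogomolov conjectures for split maps in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Manin--Mumford and Bogomolov conjectures in characteristic $p$ for products of non-isotrivial rational maps that do not come from algebraic groups. Wildly ramified and inseparable maps are allowed.
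\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $K$ be the function field of a curve over $k$. For $f\in\Kb(z)$ of degree at least two, $\Prep(f)$ is the set of preperiodic points and $\hh_f$ is the canonical height. The map $f$ is \emph{isotrivial} if it is conjugate to an element of $k(z)$. A \emph{split map} is an endomorphism $(f_1,\dots,f_n)$ of $(\PP^1)^n$ with all $\deg f_i\geq2$. An irreducible subvariety is \emph{small} if, for every $\epsilon>0$, its points with $\sum\hh_{f_i}(x_i)<\epsilon$ are Zariski dense in it. This holds in particular if its preperiodic points are dense.

We call $f$ \emph{dynamically affine} if $\pi\widetilde f=f\pi$, where $\widetilde f$ is an affine self-map of a connected one-dimensional algebraic group $\GG$ and $\pi:\GG\to\PP^1$ is nonconstant. Besides power, Chebyshev and Latt\`es maps, this class contains the additive polynomials and their quotients.

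The dynamical Manin--Mumford and Bogomolov conjectures \cite{Zh,GTZ} predict that, apart from examples coming from groups, a subvariety is preperiodic if it has dense preperiodic points, or if it is merely small. For split maps in characteristic zero this is due to Ghioca, Nguyen and Ye \cite{GNY1,GNY2} (see also \cite{MSW}), and over function fields of characteristic zero to Mavraki and Schmidt \cite{MS}. These proofs rest on the rigidity of complex Julia sets \cite{Le,LP}. Ji and Yap \cite{JY} recently proved a non-archimedean rigidity theorem, in residue characteristic zero.

In characteristic $p$ there is no archimedean place, and rigidity at a single place is false (Section \ref{ex}). There are theorems for algebraic groups, such as \cite{Sc} for Drinfeld modules and \cite{XY} for abelian varieties. For general maps, Carney \cite{Ca} showed that over a global function field two maps with infinitely many common preperiodic points have the same preperiodic points. To our knowledge, no dynamical relation between the two maps was known to follow.

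Our main results are these.

\begin{teo}\label{main}
Suppose that $f$ is not isotrivial, and let $\Gamma\subset\PP^1\times\PP^1$ be a small curve for $(f,g)$ which is not a fibre of a projection. Then $g$ is not isotrivial, and one of the following holds.
\begin{itemize}
\item[(i)] Neither map is dynamically affine, and $\Gamma$ is preperiodic under $(f^a,g^b)$ for some $a,b\geq1$ with $(\deg f)^a=(\deg g)^b$.
\item[(ii)] Both maps are dynamically affine, and $\Gamma$ is the closure of the image under $\pi_f\times\pi_g$ of a coset of an algebraic subgroup of $\GG_f\times\GG_g$.
\end{itemize}
\end{teo}

We do not determine which subgroups occur in (ii).

\begin{teo}\label{high}
Let $f_1,\dots,f_n$ have the same degree, and suppose that none is isotrivial or dynamically affine. Then every small subvariety of $(\PP^1)^n$ is preperiodic under $(f_1,\dots,f_n)$.
\end{teo}

The Manin--Mumford statements over arbitrary fields of characteristic $p$ follow (Corollary \ref{any}). The proof turns on the notion of a dispersive automorphism (Definition \ref{disp}). The product formula shows that some branch of $f^{-1}\circ f$ is not dispersive (Theorem \ref{key}), and a result on the Galois groups of iterates (Proposition \ref{track}) converts this into preperiodicity.

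\section{Notations and idea of proof}

We replace $K$ by a finite extension whenever convenient. \emph{Galois stable} means stable under $\Aut(\Kb/K)$, and $C$ denotes various constants. For each place $v$ we fix an embedding $\Kb\subset\CC_v$ and work on Berkovich curves over $\CC_v$. The set of nonclassical points of the Berkovich line is $\HH$, and $\ell$ is its length measure. Let $\mu=\mu_{f,v}$ be the canonical measure of $f$, and $G=G_{f,v}$ its Arakelov--Green function. We use the following known facts.

\smallskip
\noindent(A) \cite{Ba,FR2}. Call $v$ \emph{good} if $f$ has potential good reduction at $v$, and \emph{bad} otherwise. At a good place, in a suitable coordinate, $\mu$ is the Dirac mass at the Gauss point and $G=-\log\|\cdot,\cdot\|\geq0$, where $\|\cdot,\cdot\|$ is the chordal kernel. There are finitely many bad places, and at these $\mu$ has no atoms. A bad place exists if and only if $f$ is not isotrivial, and then $\hh_f$ vanishes exactly on $\Prep(f)$.

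\smallskip
\noindent(B) \cite{BR,FR1}. We have $G(\zeta,\xi)=-\log\|\zeta,\xi\|+\beta(\zeta)+\beta(\xi)$ with $\beta$ continuous, and H\"older for the chordal metric. Thus $G$ is lower semicontinuous, bounded below, and continuous off the diagonal. Moreover
\[
\int G(\cdot,\xi)\,d\mu=0,\qquad G(f\zeta,\xi)=\int G(\zeta,\cdot)\,d(f^*\delta_\xi).
\]
For $a\neq b$ in $\PP^1(\Kb)$, the average of $\sum_vG_v$ over the conjugates of $(a,b)$ is $\hh_f(a)+\hh_f(b)$.

\smallskip
\noindent(C) \cite{BR,FR1}. A \emph{test function} on a Berkovich curve is a continuous function that is piecewise polynomial on a finite graph of nonclassical points and locally constant elsewhere. Test functions are dense among continuous functions. Put $\|\psi\|^2=\int(\psi')^2d\ell$. Pullback and pushforward by a finite map $w$ multiply $\|\psi\|^2$ by at most $\deg w$. Let $B_\eta$ be the closed disc with boundary point $\eta$. For a signed measure $\lambda$ on the line, of mass zero and finite energy,
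\begin{equation}\label{CS}
\iint G\,d\lambda\,d\lambda=\int\lambda(B_\eta)^2d\ell(\eta),\qquad
\Big|\int\psi\,d\lambda\Big|^2\leq\|\psi\|^2\iint G\,d\lambda\,d\lambda .
\end{equation}
Hence, for $w:X\to\PP^1$, a test function $\psi$ on $X$ and $\xi\in\HH$,
\begin{equation}\label{pull}
\Big|\int\psi\,\frac{d\,w^*(\delta_\xi-\mu)}{\deg w}\Big|\leq\|\psi\|\sqrt{\frac{G(\xi,\xi)}{\deg w}}.
\end{equation}

\smallskip
\noindent(D) \cite{Gu1,Gu2,Fa}. Let $\Lb_i$ be the canonical adelic line bundle of $f_i$, pulled back to $(\PP^1)^n$. It is nef. Put $\Lb=\sum\Lb_i$. By Zhang's inequalities, a subvariety $V$ of dimension $m$ is small if and only if $\Lb^{m+1}\cdot V=0$. In that case the Galois orbits of a generic net of points of $V$ with heights tending to zero equidistribute, at each place, to the normalized measure $c_1(\Lb|_V)^m$. On a curve where $x_i$ is nonconstant, the same holds with $\Lb_i$ in place of $\Lb$.

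\smallskip
The next four lemmas are of a standard kind (compare \cite{MSW} for the first and \cite{FR1} for the third).

\begin{lemma}\label{slice}
If $V$ is small and $a\in\Prep(f_i)$, then every component of $V\cap\{x_i=a\}$ is small.
\end{lemma}

\begin{proof}
We may assume that $x_i$ is nonconstant on $V$. Nefness gives $\Lb^m\cdot\Lb_i\cdot V=0$. So if $\mathsf s$ is a section of $L_i$ vanishing at $a$, then
\[
\Lb^m\cdot\operatorname{div}(\mathsf s|_V)=\sum_v\int\log\|\mathsf s\|_v\,c_1(\Lb|_V)^m .
\]
By equidistribution on $V$ and on $\PP^1$, the map $x_i$ pushes this measure to $\deg_L(V)\mu_{f_i}$. The right side is therefore $\deg_L(V)\hh_{f_i}(a)=0$.
\end{proof}

Let $\Gamma$ be as in Theorem \ref{main}, with projections $x,y$. By (D),
\begin{equation}\label{meas}
x^*\mu_f/\deg x=y^*\mu_g/\deg y\quad\text{at every place.}
\end{equation}
By (A), $f$ and $g$ have the same bad places, so $g$ is not isotrivial. By Lemma \ref{slice}, one coordinate of a point of $\Gamma$ is preperiodic if and only if the other is.

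In the rest of this section $f$ is any non-isotrivial map.

\begin{lemma}\label{north}
Only finitely many points of $\Prep(f)$ have a given degree $r$ over $K$.
\end{lemma}

\begin{proof}
We may enlarge $k$ and assume it uncountable. View effective divisors of degree $r$ on $\PP^1_K$ as points of $\PP^r(K)$. Those supported on $\Prep(f)$ have height at most some $C$. The points of height at most $C$ are the $k$-points of a scheme of finite type, and those whose first $n$ images under $f_*$ also have height at most $C$ form a constructible set $\mathcal T_n$. By (A), $\bigcap\mathcal T_n$ is the set of divisors supported on $\Prep(f)$, so it is countable. If it were infinite, each $\mathcal T_n$ would contain a dense open subset of one positive-dimensional component of its closure, and it would be uncountable.
\end{proof}

For a set $T\subset\PP^1(\CC_v)$ with $D$ elements, put $\mathcal E_v(T)=D^{-2}\sum_{b\neq b'\in T}G(b,b')$.

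\begin{lemma}\label{quant}
We have $\mathcal E_v(T)\geq-CD^{-1/2}$. If a test function $\psi$ is constant on each closed disc of chordal radius $e^{-\sqrt D}$, then
\[
\Big|\frac1D\sum_{b\in T}\psi(b)-\int\psi\,d\mu\Big|^2\leq\|\psi\|^2\big(\mathcal E_v(T)+CD^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Replace each $b$ by the boundary point $b^*$ of the disc of that radius around it. By (B), $G(b^*,b'^*)\leq G(b,b')+CD^{-1/2}$ and $G(b^*,b^*)\leq\sqrt D+C$. Apply \eqref{CS} to $D^{-1}\sum\delta_{b^*}-\mu$.
\end{proof}

\begin{lemma}\label{diag}
Let $Z$ be a Galois stable finite union of small curves for $(f,f)$, none of them a fibre or the diagonal $\Delta$. Regard the fibre $Z(a)$ over $a$ and the intersection $Z\cdot\Delta$ as divisors on $\PP^1$. There are constants $E_v(Z)$ such that
\[
\sum_{b\in Z(a)}G(a,b)=E_v(Z)+\sum_{c\in Z\cdot\Delta}G(a,c),\qquad
\sum_vE_v(Z)=-\sum_{c\in Z\cdot\Delta}\hh_f(c).
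\]
In particular, $E_v(Z)$ is the $\mu$-mean of the continuous extension of $a\mapsto\sum_{b\in Z(a)}G(a,b)$.
\end{lemma}

\begin{proof}
For a nonzero section $\mathsf s$ of $\mathcal O(D)$ with its canonical norm, the function $-\log\|\mathsf s\|-\sum_{c\in\operatorname{div}\mathsf s}G(\cdot,c)$ is constant. Let $P$ be an equation of $Z$. For $\mathsf s=P(a,\cdot)$ the constant is $\rho(a)=-\int\log\|P(a,b)\|\,d\mu(b)$. Taking $\mathsf s=P(\cdot,b)$ and integrating in $b$ gives
\[
\rho(a)-\rho(a')=\int\big(G(a,\cdot)-G(a',\cdot)\big)\,d(\mathrm{pr}_{1*}\mathrm{pr}_2^*\mu),
\]
which vanishes by \eqref{meas}. Taking $\mathsf s=P|_\Delta$ now gives the first formula. For the second, sum over $v$ and over the conjugates of a general $a\in\Prep(f)$.
\end{proof}

Here is the plan. Pass to a cover $X$ of $\Gamma$ on which the branches of $f^{-1}\circ f$ become automorphisms $\sigma$. If the curves $(g^my,g^my\sigma)(X)$ have exponentially growing degrees, they equidistribute quickly. They then stay away from the diagonal, so $\sigma$ has almost no fixed points at any place. If this happened for all branches, $f$ would be almost unramified everywhere, and this contradicts Lemma \ref{diag} for the curve $f(a)=f(b)$. Section \ref{alg} shows that a failure of exponential growth ties the iterates of $f$ to those of $g$.

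\section{Flat subgroups and transversality}\label{alg}

This section is purely algebraic. The technique of passing to squares of coverings that are fibre products is used by Pakovich \cite{Pa1} and, under the name of transversality, by Llavayol and Xavier \cite{LX}. Lemma \ref{flat} is a counterpart of Pakovich's canonical orbifold \cite{Pa2}, and degree growth of curves under complex polynomials is studied in \cite{SY}. Because of wild ramification, we work with Galois groups instead of orbifolds.

Let $\kk$ be algebraically closed of characteristic $p$, let $\Omega$ be an algebraic closure of $\kk(x)$, and let $\mathcal A=\Aut(\Omega/\kk)$. This is a locally compact group. Its compact open subgroups are the groups $W=\Aut(\Omega/F)$ with $F\subset\Omega$ the function field of a curve. The field $F$ is determined up to powers of Frobenius, so its genus $\gamma(W)$ is well defined. The Riemann--Hurwitz formula and Castelnuovo's inequality give:
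\begin{itemize}
\item[(RH)] If $W'\subset W$, then $\gamma(W')\geq\gamma(W)$ and $\gamma(W')-1\geq[W:W'](\gamma(W)-1)$.
\item[(Ca)] If $W_1,W_2\subset W$ have index and genus at most $r$, then $\gamma(W_1\cap W_2)\leq3r^2$.
\end{itemize}

Let $f\in\kk(z)$ have degree $d$ and separable degree $s\geq2$. Choose $\tau\in\mathcal A$ with $\tau x=f(x)$, and put $x_n=\tau^nx$ for $n\in\mathbb Z$. Let $U_n=\tau^nU_0\tau^{-n}$ be the stabilizer of $x_n$, so that $[U_{n+1}:U_n]=s$. Set
\[
N=N_f(x)=\bigcup_nU_n,\qquad U_{-\infty}=\bigcap_nU_n .
\]
For $\sigma\in N$, the element $\sigma x_n$ is separable over $\kk(x_n)$, because each iterate of $f$ is a separable map followed by a power of Frobenius.

Let $A$ be an abelian group of prime power order greater than $4$, acting faithfully on a curve $Y$ of genus at most one. In genus one, put $Y_A=Y$. In genus zero, $A$ is conjugate to a group of dilations or of translations, and we let $Y_A$ be the complement of its fixed points. In all cases $Y_A$ is a one-dimensional group, up to the choice of an origin.

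\begin{lemma}\label{equiv}
Let $u:Y\to Y'$ be a nonconstant map between curves of the same genus, at most one. Suppose $u$ is equivariant for an abelian group $A$ of prime power order greater than $4\deg u$, acting faithfully on $Y$. Then $u$ is an affine map $Y_A\to Y'_A$. In particular, the field extension it defines is normal.
\end{lemma}

\begin{proof}
The image of $A$ in $\Aut Y'$ has order greater than $4$, so $Y'_A$ is defined. Genus one is clear. In genus zero $A$ acts freely on $Y_A$, so the preimage of a fixed point consists of fixed points. Thus $u$ is a monomial, or a polynomial such that $u(z+a)-u(z)$ is independent of $z$ for each $a\in A$. In the second case this holds for all $a$, since $|A|>\deg u$.
\end{proof}

\begin{lemma}\label{crit}
There is a constant $M_d$ such that each of the following implies that $f$ is dynamically affine.
\begin{itemize}
\item[(a)] There are a function field $F\ni x$ with $\tau F\subset F$ and a group $H\subset\mathcal A$ with $\tau^{-1}H\tau\subset H$, such that $H$ preserves $F$ and induces on it a finite group of order at least $M_d$.
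\item[(b)] $N$ has a compact open normal subgroup.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $Y$ be the curve with function field $F$. Then $\tau$ induces $\widetilde f:Y\to Y$ with $x\widetilde f=fx$. It has degree $d$ and separable degree $s$, so $Y$ has genus at most one. It is equivariant for an endomorphism $\alpha$ of the finite group induced by $H$, and $|\ker\alpha|\leq d$. Every sufficiently large finite group has an abelian subgroup $A$ of prime power order greater than $4d^2$. By Lemma \ref{equiv}, $\widetilde f$ is affine both as a map $Y_A\to Y_{\alpha A}$ and as a map $Y_{\alpha A}\to Y_{\alpha^2A}$. Then $Y_A=Y_{\alpha A}$, since each is the locus where the separable part of $\widetilde f$ is unramified.

(b) The subgroup lies in some $U_n$. Conjugating by $\tau^{-n}$, we may assume it lies in $U_0$, and then it fixes $F=\kk(Nx)$. Being separable over $\kk(x)$, the field $F$ is a function field, and $\tau F\subset F$. Apply (a) with $H=U_j$ for large $j$.
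\end{proof}

\emph{For the rest of the section, $f$ is not dynamically affine.}

\begin{defi}
A compact subgroup of $\mathcal A$ is \emph{flat} if every compact open subgroup containing it has genus at most one.
\end{defi}

By (RH), the intersection of an infinite strictly decreasing sequence of compact open subgroups of bounded genus is flat. In particular $U_{-\infty}$ is flat.

\begin{lemma}\label{flat}
The group $U_{-\infty}$ has a smallest flat subgroup $S$, and $S$ is open in it.
\end{lemma}

\begin{proof}
Let $W_1\cap U_{-\infty}$ and $W_2\cap U_{-\infty}$ be flat, with $W_1,W_2$ compact open. By (Ca), $W_1\cap W_2\cap U_n$ has bounded genus as $n\to-\infty$. So the flat open subgroups of $U_{-\infty}$ are closed under finite intersections. Every flat subgroup of $U_{-\infty}$ is an intersection of flat open ones, so it suffices to bound their index. We may consider only normal ones.

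Suppose one has very large index $j$. It defines a Galois extension of $\bigcup\kk(x_n)$, which descends to a Galois extension $F_m/\kk(x_m)$ of degree $j$ for some $m$. Put $F_n=F_m(x_n)$ for $n\leq m$. Then $[F_n:\kk(x_n)]=j$ and $[F_n:F_{n+1}]=d$ for $n<m$; that is, the squares formed by these fields are transverse. After lowering $m$, all the $F_n$ have the same genus, at most one.

Apply Lemma \ref{equiv} to each step, with one fixed abelian subgroup of the Galois group. It shows that $F_n/F_m$ is normal. By transversality $x_n$ has the same minimal polynomial over $F_m$ as over $\kk(x_m)$, so $U_mx_n\subset F_n$. Applying $\tau^{-n}$ gives $[\kk(U_ix):\kk(x)]\leq j$ for all $i$. Hence the pointwise stabilizer of $Nx$ is open, contrary to Lemma \ref{crit}(b).
\end{proof}

\begin{lemma}\label{norm}
The normalizer $H$ of $S$ in $U_0$ is $U_{-\infty}$.
\end{lemma}

\begin{proof}
Both $U_{-\infty}$ and $\tau$ normalize $S$, so $U_{-\infty}\subset H$ and $\tau^{-1}H\tau\subset H$. Suppose $\sigma\in H$ lies in $U_{-l}\setminus U_{-l-1}$. The points $\tau^{-i}\sigma\tau^ix_{-j}$ with $0\leq i<j-l$ are distinct, so we can choose $j$ with $|Hx_{-j}|\geq M_d$. Let
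\[
F=\kk\big(\tau^i\eta x_{-j}:\ i\geq0,\ \eta\in H\big).
\]
This field contains $x$, is mapped into itself by $\tau$ and $H$, and is separable over $\kk(x_{-j})$.

Write $S=W\cap U_{-\infty}$ with $W$ compact open. The groups $W_n=W\cap U_n$ decrease to $S$ as $n\to-\infty$. So for very negative $n$, the group $W_n$ fixes each element of the finite set $Hx_{-j}$ and lies in $\tau W\tau^{-1}$. Then $W_n\subset\tau W_n\tau^{-1}$, so $W_n$ fixes $F$. Hence $F$ is a function field, contrary to Lemma \ref{crit}(a).
\end{proof}

\begin{lemma}\label{genus}
For each $r$ there is $n(r)\geq0$ such that every $\sigma\in N$ with $\gamma(U_0\cap\sigma U_0\sigma^{-1})\leq r$ lies in $U_{n(r)}$.
\end{lemma}

\begin{proof}
Otherwise, conjugating by powers of $\tau$, we find for infinitely many $j$ an element $\sigma_j\in U_0\setminus U_{-1}$ with $\gamma(U_{-j}\cap\sigma_jU_{-j}\sigma_j^{-1})\leq r$. By (RH), a cluster point $\sigma\in U_0\setminus U_{-1}$ satisfies this inequality for every $j$. So $U_{-\infty}\cap\sigma U_{-\infty}\sigma^{-1}$ is flat, and its smallest flat subgroup is both $S$ and $\sigma S\sigma^{-1}$. This contradicts Lemma \ref{norm}.
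\end{proof}

\begin{prop}\label{track}
For each $r$ there is an integer $c=c(r)$ with the following property. If $W\subset N$ is an open subgroup with $\gamma(W\cap U_n)\leq r$ and $W\not\subset U_{n+c}$, then $[U_n:W\cap U_n]\leq c$.
\end{prop}

\begin{proof}
We may take $n=0$. The groups $W_i=W\cap U_i$, $i\geq0$, have genus at most $r$, and $[W_{i+1}:W_i]\leq s$. Put $i=n(1)$ and assume $W\not\subset U_i$. Let $j>i$ be minimal with $W_j\neq W_i$, and take $\sigma\in W_j\setminus U_{j-1}$.

Since $[W_j:W_i]\leq s$, (Ca) bounds the genus of $W_i\cap\sigma W_i\sigma^{-1}$, and hence that of $U_i\cap\sigma U_i\sigma^{-1}$. By Lemma \ref{genus}, $j$ is bounded in terms of $r$ and $f$.

The group $Q=U_0\cap\sigma U_0\sigma^{-1}$ has index at most $s^j$ in $U_0$. It has genus at least two, because $\sigma\notin U_{n(1)}$. Its subgroup $W_0\cap\sigma W_0\sigma^{-1}$ has bounded genus by (Ca), and so has bounded index in $Q$ by (RH). This bounds $[U_0:W_0]$.
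\end{proof}

\begin{clly}\label{core}
\begin{itemize}
\item[(a)] $N$ has a smallest noncompact open subgroup $N^\circ=N_f^\circ(x)$, and its index is finite.
\item[(b)] No noncompact open subgroup of $N$ has a compact open normal subgroup.
\item[(c)] Let $g$ satisfy the same hypotheses as $f$, and let $y\in\Omega\setminus\kk$. If $N_f(x)\cap N_g(y)$ is not compact, then $N_f^\circ(x)=N_g^\circ(y)$.
\end{itemize}
\end{clly}

\begin{proof}
If $W\subset N$ is open and noncompact, then $\gamma(W\cap U_n)\leq1$ for large $n$ by (RH). So $[N:W]\leq c(1)$, which gives (a). A compact open normal subgroup of $W$ would have finitely many conjugates in $N$, and their intersection would contradict Lemma \ref{crit}(b). In (c), both groups are the smallest noncompact open subgroup of $N_f(x)\cap N_g(y)$.
\end{proof}

\section{Examples}\label{ex}

The two examples below are not used in the proofs. In both, $K=\overline{\FF}_p(t)$.

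First let $f=tz+z^p$ and $g=(t+1)z+z^p$. These maps commute, so the diagonal is small. They belong to the Carlitz module, and $t$ and $t+1$ are coprime, so $\ker f^i\cap\ker g^j=0$ for all $i,j$. Hence $(f^i,g^j)$ maps $\Delta$ birationally onto its image, and $\Delta$ is not preperiodic under any $(f^a,g^b)$. So alternative (ii) of Theorem \ref{main} is needed.

Now let $p\geq5$, $f=(z^p-z)/t$ and $g=f+z^2$. At the place $t=0$, each map expands each of the $p$ residue classes of $\FF_p[[t]]$ bijectively onto $\FF_p[[t]]$. So $\mu_f=\mu_g$ is the Haar measure of $\FF_p[[t]]$, and the Lyapunov exponents are positive. In residue characteristic zero, this would force $\Delta$ to be preperiodic \cite[Theorem 1.1]{JY}. Here it is not: a root of $z^{p-1}=t+1$ is fixed by $f$, while its $g$-orbit is unbounded at the place $t=\infty$. This is why the next section uses all places together.

\section{Dispersive automorphisms}

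Let $f,g,\Gamma$ be as in Theorem \ref{main}. Let $X$ be a smooth projective curve with a surjection $(x,y):X\to\Gamma$ such that the extension $\Kb(X)/\Kb(f(x))$ is normal, and let $\Sigma$ be its automorphism group. We may assume that all of this is defined over $K$. The measure $\mu_X=x^*\mu_f/\deg x$ and the set $x^{-1}(\Prep f)$ are $\Sigma$-invariant.

Call $w:X\to\PP^1$ \emph{admissible} if $g^iw=g^jy$ for some $i,j\geq0$. Then
\[
w^*\mu_g=(\deg w)\mu_X,\qquad \frac{\hh_g\circ w}{\deg w}=\frac{\hh_g\circ y}{\deg y},\qquad w^{-1}(\Prep g)=x^{-1}(\Prep f).
\]
So for $\sigma\in\Sigma$ the curve $Z_w=(w,w\sigma)(X)$ is small for $(g,g)$. Its two projections have the same degree $D_w$ and the same inseparable degree. Since they generate its function field, both are separable.

\begin{defi}\label{disp}
The automorphism $\sigma$ is \emph{dispersive} if there is a constant $c_0$ such that for every $D_0\geq2$ there are finitely many admissible maps $w$, of degree at most $D_0^{c_0}$, with these properties: the curves $Z_w$ are distinct and different from $\Delta$, their union $Z$ is Galois stable, and $D=\sum D_w\geq D_0$.
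\end{defi}

For such a union $Z$, consider the probability measure
\[
\lambda_Z=\sum_w\frac{D_w}{D}\,(w,w\sigma)_*\mu_X
\]
on the product of two Berkovich lines. In the next three lemmas $\mu$ and $G$ refer to $g$.

\begin{lemma}\label{prod}
Let $v$ be a bad place. Then $\lambda_Z\to\mu\otimes\mu$ as $D\to\infty$. Moreover, let $\kappa$ be a continuous function such that each $\kappa(a,\cdot)$ is bounded above by a test function $\psi_a$ as in Lemma \ref{quant}, with $\int\psi_a\,d\mu\leq I$ and $\|\psi_a\|\leq M$. Then
\[
\int\kappa\,d\lambda_Z\leq I+CMD^{-1/4}.
\]
\end{lemma}

\begin{proof}
For all but finitely many $a\in\Prep(g)$, the fibre $Z(a)$ consists of $D$ distinct preperiodic points. Let $\mathcal P$ be a finite Galois stable set of such $a$. By (B), $\sum_v\sum_{a\in\mathcal P}\mathcal E_v(Z(a))=0$. The terms are nonnegative at good places and at least $-CD^{-1/2}$ at bad places. So at each bad place the average of $\mathcal E_v(Z(a))$ over $\mathcal P$ is at most $CD^{-1/2}$.

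In the same way $\mathcal E_v(\mathcal P)\leq C|\mathcal P|^{-1/2}$, so $\mathcal P$ equidistributes to $\mu$ as it grows. Therefore
\[
\int\kappa\,d\lambda_Z=\lim_{|\mathcal P|\to\infty}\frac1{|\mathcal P|}\sum_{a\in\mathcal P}\frac1D\sum_{b\in Z(a)}\kappa(a,b).
\]
Apply Lemma \ref{quant} to each $Z(a)$ and average, using Cauchy--Schwarz. This gives the inequality. Taking for $\kappa$ a product of two test functions gives the convergence.
\end{proof}

\begin{lemma}\label{good}
Let $\sigma$ be dispersive.
\begin{itemize}
\item[(a)] If $\sigma$ fixes $z\in X(\Kb)$, then $x(z)\in\Prep(f)$.
\item[(b)] At a good place, $\sigma$ is not in the inertia group of any atom of $\mu_X$.
\end{itemize}
\end{lemma}

\begin{proof}
At a bad place, $E_v(Z)\geq D\int\kappa\,d\lambda_Z$ for every continuous $\kappa\leq G$. Since $G$ is lower semicontinuous and $\iint G\,d\mu\,d\mu=0$, Lemma \ref{prod} gives $E_v(Z)\geq-o(D)$. By Lemma \ref{diag},
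\begin{equation}\label{little}
\sum_{v\text{ good}}E_v(Z)+\sum_{c\in Z\cdot\Delta}\hh_g(c)\leq o(D),
\end{equation}
and all terms on the left are nonnegative.

(a) Each $Z_w$ meets $\Delta$ at $w(z)$, whose height is at least $D_w\hh_g(y(z))/\deg y$. So \eqref{little} forces $\hh_g(y(z))=0$.

(b) Suppose $\sigma$ fixes the atom $o$ and acts trivially on its residue curve. Use coordinates in which $f$ and $g$ have good reduction. By the stability theorem \cite[5.3.2]{BGR}, the completion of $\CC_v(X)$ at $o$ has an orthonormal basis $(e_i)$ over the completion of $\CC_v(f(x))$ for the Gauss norm. Put $\rho=\max|e_i\sigma-e_i|_o<1$. Every admissible $w$ sends $o$ to the Gauss point, so $|w|_o=1$ and $|w\sigma-w|_o\leq\rho$. Hence $E_v(Z)\geq D\mu_X(\{o\})\log(1/\rho)$, contrary to \eqref{little}.
\end{proof}

For $\xi\in\HH$, let $\nu_n^\xi$ be the normalized pullback of $\delta_\xi$ under $f^nx$.

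\begin{lemma}\label{bad}
If $\sigma$ is dispersive and $v$ is bad, then $\nu_n^\xi(\Fix\sigma)=O(n^{-3})$, uniformly for $\xi$ in a bounded subset of $\HH$.
\end{lemma}

\begin{proof}
Choose a piecewise linear test function $\varphi$ such that $\{\varphi<-2\}$ and $\{\varphi>2\}$ have positive $\mu$-measure. The functions $\theta_\pm=\min(1,\max(0,2\pm\varphi))$ then have integrals at most some $\vartheta<1$. Put $r=\lfloor n^{1/3}\rfloor$ and
\[
\kappa(a,b)=\max\Big(0,\ 1-\max_{0\leq j<r}\big|\varphi(g^{rj}a)-\varphi(g^{rj}b)\big|\Big).
\]
Then $\kappa(a,\cdot)\leq\psi_a=\prod_{j<r}\theta_{\epsilon_j}\circ g^{rj}$, where $\epsilon_j$ is $+$ if $\varphi(g^{rj}a)\geq0$ and $-$ otherwise. We have $\|\psi_a\|\leq e^{Cr^2}$. Since $g$ is Lipschitz, $\psi_a$ is constant on discs of radius $e^{-Cr^2}$.

For $0\leq\chi\leq1$, apply \eqref{CS} to the function $g^r_*\theta_\pm/\deg g^r$ and the measure $(\chi-\int\chi\,d\mu)\mu$. This gives
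\[
\int\theta_\pm\cdot(\chi\circ g^r)\,d\mu\leq\vartheta\int\chi\,d\mu+C2^{-r/2}.
\]
By induction on the number of factors, $\int\psi_a\,d\mu\leq\vartheta^r+C2^{-r/2}$.

Take $D_0=2^{n/(2c_0)}$ in Definition \ref{disp}, and put $\Phi=\sum_w(D_w/D)\,\kappa(w,w\sigma)$. This is a nonnegative test function on $X$ which equals $1$ on $\Fix\sigma$, and $\|\Phi\|\leq e^{Cr^2}2^{n/4}$. For large $n$, inequality \eqref{pull} for $f^nx$ and Lemma \ref{prod} give
\[
\nu_n^\xi(\Fix\sigma)\leq\int\kappa\,d\lambda_Z+C\|\Phi\|2^{-n/2}
\leq\vartheta^r+C2^{-r/2}+e^{Cr^2}\big(D_0^{-1/4}+2^{-n/4}\big).
\]
The right side decays faster than any power of $n$.
\end{proof}

\begin{teo}\label{key}
Some $\sigma\in\Sigma$ with $x\sigma\neq x$ is not dispersive.
\end{teo}

\begin{proof}
Suppose all of them are. In this proof $\mu$ and $G$ refer to $f$, and $d=\deg f$. Write $f(z)=h(z)^q$ with $h$ separable. Let $Z_0$ be the curve $h(a)=h(b)$ with the diagonal removed. We show that the $E_v(Z_0)$ have sum zero, vanish at good places, and are negative at bad places. Since a bad place exists, this is absurd.

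\smallskip
\emph{Step 1: if $h$ has local degree greater than one at $x(z)$, for a classical or Berkovich point $z$, then $z$ is fixed by some $\sigma\in\Sigma$ with $x\sigma\neq x$.}

The fibre of $h$ through $x(z)$, with multiplicities, is formed by the values at $z$ of the distinct maps $x\sigma$. So $x\sigma(z)=x(z)$ for some $\sigma$ with $x\sigma\neq x$. The stabilizer of $x$ in $\Sigma$ is transitive on the fibres of $x$, and we compose $\sigma$ with a suitable element of it.

By Lemma \ref{good}(a), all points of $Z_0\cdot\Delta$ are therefore preperiodic. By Lemma \ref{diag}, $\sum_vE_v(Z_0)=0$.

\smallskip
\emph{Step 2: good places.}

Use a coordinate in which $f$, and hence $h$, has good reduction. If the reduction of $h$ were inseparable, the inertia group of a point of $X$ above the Gauss point would not fix $x$. This is excluded by Lemma \ref{good}(b). So, for $a$ in a general residue class, no point of $Z_0(a)$ or of $Z_0\cdot\Delta$ lies in the class of $a$. Thus $E_v(Z_0)=0$.

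\smallskip
\emph{Step 3: a bound at a bad place with $E_v(Z_0)\geq0$.}

Put $u(\zeta)=G(\zeta,\zeta)$. This is the energy of $\delta_\zeta-\mu$, so $u>0$. By (B), for $\zeta\in\HH$,
\[
u(f\zeta)=q\big(u(\zeta)+\phi(\zeta)\big),\qquad
\phi(\zeta)=\int G(\zeta,\cdot)\,d\big(h^*\delta_{h\zeta}-\delta_\zeta\big)\geq-C .
\]
If $h$ has local degree one at $\zeta$, then Lemma \ref{diag} and the continuity of $G$ off the diagonal give
\begin{equation}\label{phi}
\phi(\zeta)=E_v(Z_0)+\sum_{c\in Z_0\cdot\Delta}G(\zeta,c).
\end{equation}

Fix $\xi\in\HH$ and put $\mu_n=d^{-n}(f^n)^*\delta_\xi=x_*\nu_n^\xi$. Let $p_n$ be the $\mu_n$-measure of the set where $h$ has local degree greater than one. By Step 1 and Lemma \ref{bad}, $p_n=O(n^{-3})$. Since $u\leq u\circ f+C$, on the support of $\mu_n$ we have $G(\zeta,c)\leq u(\zeta)+C\leq Cn$. Also $\int G(\cdot,c)\,d\mu_n=d^{-n}G(\xi,f^nc)$. So \eqref{phi} yields
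\[
\int\phi\,d\mu_n\geq E_v(Z_0)-Cd^{-n}-Cnp_n\geq-Cn^{-2}.
\]
Hence the numbers $a_n=\int u\,d\mu_n$ satisfy $a_n\leq a_{n-1}/q+Cn^{-2}$. As $u$ is lower semicontinuous and $\mu_n\to\mu$, we have $\int u\,d\mu\leq\liminf a_n$. If $q>1$ then $a_n\to0$, which is impossible. So $q=1$ and $\int u\,d\mu<\infty$.

\smallskip
\emph{Step 4: this bound is impossible.}

Put $\omega(\eta)=\mu(B_\eta)(1-\mu(B_\eta))$. Choose a compact segment $J$ in the interior of an arc joining two points of the support of $\mu$. Integrating \eqref{CS} for $\delta_\zeta-\mu$ against $d\mu(\zeta)$ shows that $\omega$ is $\ell$-integrable on $\bigcup f^{-n}(J)$.

Almost every $\xi\in J$ is of type III, and both components of its complement have measure at least some fixed $c_1>0$. If $f^n\zeta=\xi$, the image of each component of the complement of $\zeta$ contains one of these. So $\omega\geq c_1d^{-n}/2$ almost everywhere on $f^{-n}(J)$.

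Let $m_n$ be the local degree of $f^n$. Uniformly for $\xi\in J$ we have $\int\log m_n\,d\mu_n\leq(\log d)\sum_jp_j\leq C$. At type III points $f^n$ multiplies length by $m_n$, so Jensen's inequality gives
\[
\ell\big(f^{-n}(J)\big)=d^n\int_J\Big(\int m_n^{-2}\,d\mu_n\Big)d\ell(\xi)\geq c_2d^n
\]
with $c_2>0$. Thus $\epsilon\,\ell\{\omega\geq\epsilon\}$ does not tend to zero with $\epsilon$, and $\omega$ is not integrable. Therefore $E_v(Z_0)<0$ at every bad place.
\end{proof}

\section{Preperiodicity}

We use Section \ref{alg} with $\kk=\Kb$. A purely inseparable map has at least three fixed points and is conjugate to a power of Frobenius, so $f$ and $g$ have separable degree at least two. Let $(x,y)\in\Gamma(\Omega)$ be a generic point. Let $U_n$ and $V_m$ be the stabilizers of $f^n(x)$ and $g^m(y)$, with unions $N_f$ and $N_g$.

We define an open subgroup $\mathcal B\subset\mathcal A$. If $g$ is not dynamically affine, $\mathcal B$ is the normalizer of $N_g^\circ$. If it is, choose $\widetilde y\in\GG_g(\Omega)$ above $y$ and put
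\[
\mathcal B=\{\sigma:\ \sigma\widetilde y-\widetilde y\in\GG_g(\Kb)\}.
\]

\begin{lemma}\label{big}
The group $\mathcal B\cap N_f$ is not compact.
\end{lemma}

\begin{proof}
Fix $n\geq0$. Let $\Kb(X)$ be a finite normal extension of $\Kb(f^{n+1}x)$ containing $x$, $y$ and, in the affine case, $\widetilde y$. Theorem \ref{key}, applied to the small curve $(f^n,\mathrm{id})(\Gamma)$, gives $\sigma\in U_{n+1}\setminus U_n$ that is not dispersive on $X$. It suffices to show that $\sigma\in\mathcal B$. Suppose not.

If $g$ is not dynamically affine, then $N_g\cap\sigma N_g\sigma^{-1}$ is compact by Corollary \ref{core}(c). So for $w=g^my$ we have
\[
D_w=[V_m:V_m\cap\sigma V_m\sigma^{-1}]\geq2^m/C,
\]
while $\deg w=(\deg g)^m\deg y$. Hence $\sigma$ is dispersive.

If $g$ is dynamically affine, the locus of $(\widetilde y,\sigma\widetilde y)$ is not a coset of the diagonal. So only finitely many translations $(a,a)$ preserve it. Let $a$ range over the kernel of the linear part of $\widetilde g^{\,m}$. The maps $w=\pi_g(\widetilde y+a)$ are admissible and have the same degree as $y$. The curves $Z_w$ form a Galois stable set whose size tends to infinity with $m$. Discarding repetitions and $\Delta$, we see again that $\sigma$ is dispersive.
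\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Neither map is isotrivial, so the situation is symmetric in $f$ and $g$.

Suppose first that $g$ is dynamically affine. The stabilizer of $\widetilde y$ in $\mathcal B\cap N_f$ is compact, open and normal. By Lemma \ref{big} and Corollary \ref{core}(b), $f$ is dynamically affine. Choose $\widetilde x\in\GG_f(\Omega)$ above $x$. The union of the stabilizers of the points $\widetilde f^{\,n}(\widetilde x)$ has finite index in $N_f$, and it moves $\widetilde x$ by constant translations. Its intersection with $\mathcal B$ is not compact. So infinitely many translations preserve the locus of $(\widetilde x,\widetilde y)$, which is therefore a coset. This is (ii).

Now suppose that neither map is dynamically affine. By Lemma \ref{big}, $N_f^\circ\subset\mathcal B$. So $N_f^\circ\cap N_g^\circ$ is open and normal in $N_f^\circ$. By Corollary \ref{core} it is not compact, and $N_f^\circ=N_g^\circ$.

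It follows that $W=V_m\cap N_f$ has bounded index in $V_m$. Let $n=n_m\geq0$ be minimal with $W\subset U_n$. Then $W=U_n\cap V_m$, and $n_m\to\infty$. For $i\geq0$, the genus of $W\cap U_i$ is at most the geometric genus $r$ of $\Gamma$. If $n>c(r)$, Proposition \ref{track} at level $n-1-c(r)$ bounds $[U_n:W]$; for smaller $n$ a bound is clear. Thus:
\begin{itemize}
\item[$(*)$] The separable degrees of both projections of $\Gamma_m=(f^{n_m},g^m)(\Gamma)$ are bounded in terms of $f$, $g$ and the bidegree of $\Gamma$.
\end{itemize}

We claim that the full degrees are bounded. At least one of the projections $x',y'$ of $\Gamma_m$ is separable. Suppose, say, that $\deg x'$ is bounded and $\deg y'\to\infty$ along a subsequence. At a bad place, \eqref{pull} and \eqref{meas} show that $x'_*y'^*\delta_\xi/\deg y'$ converges to $\mu_f$. By $(*)$ these measures are supported on boundedly many points. So $\mu_f$ has finite support, contrary to (A).

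The curves $\Gamma_m$ are small, defined over $K$, and of bounded bidegree. Fix a sufficiently large finite set of points $a_i\in\Prep(f)$. Each $\Gamma_m$ contains points $(a_i,b_i)$ with $b_i\in\Prep(g)$ of bounded degree over $K$, and by B\'ezout's theorem these points determine it. By Lemma \ref{north} there are only finitely many curves $\Gamma_m$.

So some $\Gamma_m$ is invariant under $(f^a,g^b)$ with $a,b\geq1$. Both $(\deg f)^a$ and $(\deg g)^b$ equal the degree of the induced self-map. All forward images of $\Gamma$ under $(f^a,g^b)$ are components of $(f^{n_m},g^m)^{-1}(\Gamma_m)$, so $\Gamma$ is preperiodic. This is (i).
\end{proof}

\section{Higher dimensions and arbitrary fields}

To pass from curves to subvarieties we rule out families of small curves. We return to the notation of Section \ref{alg}.

\begin{lemma}\label{count}
If $f$ is not dynamically affine, then the orbit of $x$ under the normalizer of $N^\circ$ is countable.
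\end{lemma}

\begin{proof}
Put $U_n^\circ=U_n\cap N^\circ=\tau^nU_0^\circ\tau^{-n}$, and fix $j$ with $s^j\geq M_d$. If $\sigma$ normalizes $N^\circ$, then $\sigma U_m^\circ\sigma^{-1}\supset U_0^\circ$ for some $m$. Only countably many compact subgroups of $N$ contain $U_0^\circ$. So if the lemma fails, there is $m$ such that the common normalizer of $U_m^\circ$ and $U_{m+j}^\circ$ has an uncountable orbit. We may take $m=0$.

Let $F$ be the separable extension of $\kk(x)$ with $\Aut(\Omega/F)=U_0^\circ$, and let $F'\subset F$ be the subfield fixed by $U_j^\circ$. Then $\tau F\subset F$, and $F$ and $F'$ have the same genus, at most one. The common normalizer permutes the fields $F^{p^i}$, so a subgroup of countable index preserves $F$. Hence infinitely many automorphisms of $F$ preserve $F'$.

In genus zero these automorphisms form an infinite algebraic subgroup of $\mathrm{PGL}_2$, which contains arbitrarily large abelian subgroups of prime power order. So $F/F'$ is Galois by Lemma \ref{equiv}. In genus one it is Galois in any case. Thus $U_j^\circ$ preserves $F$ and induces a group of order $s^j$, contrary to Lemma \ref{crit}(a).
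\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
Let $V$ be small. Consider a minimal set of coordinates that is algebraically dependent on $V$, say $x_1,\dots,x_r$. The corresponding projection of $V$ is a small hypersurface $H\subset(\PP^1)^r$. If $r\leq2$, then $H$ is preperiodic by (A) and Theorem \ref{main}.

Suppose $r\geq3$. The components of the general fibres of $(x_3,\dots,x_r)$ on $H$ form a nonconstant irreducible family of curves in $\PP^1\times\PP^1$, none of them a fibre. By Lemma \ref{slice}, a dense set of members is small for $(f_1,f_2)$. For these members, $(*)$ bounds $n_m$ in terms of $m$ alone. So there is $C$ such that for each $m$ there is $n$ with
\[
[V_m:U_n\cap V_m]\leq C
\]
for all small members. This index is the separable degree of a projection, so it is constant on a dense open part of the family.

Extend scalars to an uncountable algebraically closed field. By specialization, the maps are still not dynamically affine. Uncountably many members now satisfy the inequality for all $m$, so that $N_{f_1}\cap N_{f_2}$ is not compact. Choose generic points $(x,y)$ of these curves with one fixed $y$. By Corollary \ref{core}(c), they all satisfy $N^\circ_{f_1}(x)=N^\circ_{f_2}(y)$. So these uncountably many $x$ lie in one orbit of the normalizer of that group, contrary to Lemma \ref{count}.

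Hence $r\leq2$ always. The pullbacks of the hypersurfaces $H$ then intersect in a set of dimension $\dim V$, so $V$ is a component of it. The same is true of each forward image of $V$ and the corresponding images of the $H$. There are finitely many possibilities, so $V$ is preperiodic.
\end{proof}

\begin{clly}\label{any}
Theorems \ref{main} and \ref{high} hold over any algebraically closed field of characteristic $p$, with ``small'' replaced by ``having Zariski dense preperiodic points'' and ``isotrivial'' by ``conjugate to a map over $\overline{\FF}_p$''.

In particular, suppose that $f$ is neither dynamically affine nor conjugate to a map over $\overline{\FF}_p$, and that $\Prep(f)\cap\Prep(g)$ is infinite. Then the diagonal is preperiodic under some $(f^a,g^b)$, and $(\deg f)^a=(\deg g)^b$.
\end{clly}

\begin{proof}
The data are defined over the function field of a variety over $\overline{\FF}_p$. Each map that is not conjugate to one over $\overline{\FF}_p$ defines a nonconstant rational map from this variety to the moduli space of rational maps. These finitely many maps remain nonconstant on the generic fibre of a general rational fibration by curves. Let $k$ be the algebraic closure of the function field of its base. The maps in question are not isotrivial over $k$, and the theorems apply.
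\end{proof}

\end{document}
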